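\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,url}

\title{The prime $k$-tuples conjecture for almost all tuples in $\mathbb{F}_q[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sing}{\mathfrak{S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

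\begin{document}

\begin{abstract}
Fix a finite field $\F_q$ whose size exceeds an absolute constant. We prove that, for every $k$, the prime $k$-tuples conjecture in $\F_q[t]$ holds for almost all admissible tuples: among the $k$-tuples drawn from any set of $H$ polynomials there are only $O_k(H^{k-1})$ exceptions. We also obtain the Hardy--Littlewood asymptotic formula for almost all $k$-tuples, as soon as the range of the shifts is large compared with the average gap between primes. The field does not depend on $k$, and its characteristic is arbitrary.
\end{abstract}

\maketitle

\section{Introduction and statement of results}
\label{sec:introduction}

Dickson, Hardy, and Littlewood predicted that a tuple of integers has infinitely many translates consisting of primes unless a congruence forbids it. Since the work of Zhang \cite{Zhang}, Maynard \cite{Maynard}, and Tao, this is known for a positive proportion of admissible $k$-tuples, for each $k$. The proportion is small, and the parity problem stands in the way of raising it to $1$ by sieve methods alone. In this paper we raise it to $1$ in $\F_q[t]$, for all $k$ and all but finitely many $q$.

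A \emph{prime} will be a monic irreducible polynomial. A tuple of distinct elements of $\F_q[t]$, or a finite subset, is \emph{admissible} if it misses a residue class modulo every prime. Following \cite{TZ}, we call $(h_1,\dots,h_k)$ \emph{prime-producing} if $f+h_1,\dots,f+h_k$ are all prime for infinitely many $f$.

\begin{conjecture}
Every admissible tuple in $\F_q[t]$ is prime-producing.
\end{conjecture}

Castillo, Hall, Lemke Oliver, Pollack, and Thompson \cite{CHLPT} carried the Maynard--Tao method over to this setting, with the following result.

\begin{theorem*}[\cite{CHLPT}]
For each $k$, every sufficiently large admissible subset of $\F_q[t]$ contains a prime-producing $k$-tuple.
\end{theorem*}

Pairs are now well understood when $q$ is large. Sawin and Shusterman \cite{SS} proved the conjecture for $k=2$, with an asymptotic formula, when $q>685090p^2$ is a power of an odd prime $p$. Gou, Wang, and Xu \cite{GWX} recently did so for all odd $q>10^{200}$. Much less is known for longer tuples. The substitution method of Hall \cite{Hall} and Pollack \cite{Pollack} treats constant shifts, with $q$ large in terms of $k$. The asymptotic formulas of Bary-Soroker \cite{BarySoroker} and Carmon \cite{Carmon} concern a fixed degree as $q\to\infty$, so they supply only finitely many translates over any one field. For fixed $q$ and arbitrary $k$, we know of nothing in the literature beyond the positive proportion that follows from the theorem above.

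Our main result is that the proportion of exceptions tends to zero. Throughout, $q_0$ is an effectively computable absolute constant.

\begin{theorem}
\label{thm:main}
Let $q\geq q_0$ and $k\geq 1$. There is a constant $C_k$, depending only on $k$, such that for every set $\HH\subset\F_q[t]$ with $H$ elements, all but at most $C_kH^{k-1}$ of the admissible $k$-tuples with entries in $\HH$ are prime-producing.
\end{theorem}

A positive proportion of the $k$-tuples of polynomials of degree less than $D$ are admissible when $D$ is large. The conjecture therefore holds for all but a proportion $O_k(q^{-D})$ of the admissible ones. The proof shows that, when the entries are chosen one at a time, only boundedly many values have to be avoided at each step. This has the following consequence.

\begin{corollary}
\label{cor:lacunary}
Let $q\geq q_0$ and $k\geq 1$. There is a function $\psi$ such that every admissible $k$-tuple with $\deg h_1\geq\psi(0)$ and $\deg h_{j+1}\geq\psi(\deg h_j)$ for $1\leq j<k$ is prime-producing.
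\end{corollary}

We next consider the quantitative conjecture. Let $\MM_n$ be the set of monic polynomials of degree $n$, and put $|f|=q^{\deg f}$. Let $\vartheta(f)=\deg f$ if $f$ is prime, and $\vartheta(f)=0$ otherwise. For a finite set or tuple $S$ occupying $\omega_S(P)$ classes modulo the prime $P$, write
\[
\Sing_Q(S):=\prod_{P\nmid Q}\left(1-\frac{\omega_S(P)}{|P|}\right)\left(1-\frac1{|P|}\right)^{-\#S},
\qquad \Sing(S):=\Sing_1(S).
\]
We fix $\theta:=10^{-4}$.

\begin{theorem}
\label{thm:asymptotic}
Let $q\geq q_0$ and $k\geq1$. Let $H=q^D$, where $D\leq\theta n$ and $H/n\to\infty$ as $n\to\infty$. Summing over tuples $\mathbf h$ of $k$ distinct polynomials of degree less than $D$, we have
\[
\sum_{\mathbf h}\Bigl|\sum_{f\in\MM_n}\vartheta(f+h_1)\cdots\vartheta(f+h_k)-\Sing(\mathbf h)q^n\Bigr|=o(H^kq^n).
\]
\end{theorem}

About one in $n$ elements of $\MM_n$ is prime. The hypothesis $H/n\to\infty$ thus asks only that the expected number of primes among the $H$ shifts tend to infinity. For averaged formulas over $\mathbb Z$, with much longer ranges of shifts, see Balog \cite{Balog}.

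\begin{remark}
We do not prove the conjecture in full. Theorem \ref{thm:main} does not identify any particular prime-producing tuple with $k\geq3$, the function $\psi$ is ineffective, and our $C_k$ has tower-type growth. We also obtain nothing for the finitely many $q<q_0$.
\end{remark}

Theorem \ref{thm:main} comes from a form of the Maynard--Tao theorem in which one prescribes where the primes fall.

\begin{theorem}
\label{thm:bins}
Let $q\geq q_0$. Let $\mathcal C_1,\dots,\mathcal C_m$ be disjoint finite subsets of $\F_q[t]$ with admissible union, and suppose that
\[
\sum_{i=1}^m(\log\#\mathcal C_i)^{-1/2}\leq10^{-5}.
\]
Then for every large $n$ there is an $f\in\MM_n$ such that each of $f+\mathcal C_1,\dots,f+\mathcal C_m$ contains a prime.
\end{theorem}

The reason that $q_0$ is independent of $k$ is that we never have to count more than two primes at a time. All the arithmetic we need is in the next statement, where $\varphi$ is Euler's function.

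\begin{theorem}
\label{thm:pairs}
Let $q\geq q_0$. Let $S$ be a set of at most two polynomials of degree at most $\theta n$, let $Q$ be monic of degree at most $\theta n$, and suppose that $(a+h,Q)=1$ for all $h\in S$. Then
\[
\frac1{q^n}\sum_{\substack{f\in\MM_n\\ f\equiv a\ (\mathrm{mod}\ Q)}}\prod_{h\in S}\vartheta(f+h)
=\frac1{|Q|}\left(\frac{|Q|}{\varphi(Q)}\right)^{\#S}\Sing_Q(S)+O_q(q^{-2\theta n}).
\]
\end{theorem}

Several ideas in the proofs come from earlier work. Banks, Freiberg, and Maynard \cite{BFM} split a tuple into parts and used upper bounds for prime pairs to find primes in some of the parts. Tao and Ziegler \cite{TZ} used parts of rapidly growing size, with a product of sieve weights. The closest precedent for Theorem \ref{thm:bins} is due to McGrath \cite{McGrath}, who used an asymptotic second moment to find a sum of two squares in every part.

For $Q=1$ and odd $q$, the asymptotic formula in Theorem \ref{thm:pairs} is that of \cite{SS,GWX}. We need progressions, and we want to include characteristic two, so we give a separate proof. It follows the cohomological approach to factorization statistics of Hast and Matei \cite{HM} and Sawin \cite{Sawin}. Like \cite{GWX}, it combines vanishing in a linear range of degrees with Betti number bounds obtained from equations of low degree. Our vanishing argument is different. It is a local computation along a linear subspace contained in the discriminant, in the spirit of the Lefschetz theorems of Goresky and MacPherson \cite{GM}.

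Section \ref{sec:method} develops the sieve and proves Theorem \ref{thm:bins}, taking Theorem \ref{thm:pairs} for granted. Section \ref{sec:pairs} proves Theorem \ref{thm:pairs}. The results on $k$-tuples are deduced in Section \ref{sec:applications}.

\section{The Maynard--Tao method with two primes}
\label{sec:method}

The usual Maynard--Tao argument computes the mean number of primes among the shifts $f+h$ with respect to a sieve weight. Theorem \ref{thm:pairs} lets us compute the variance as well. We will choose a weight for which the number of primes in each part is concentrated near a positive mean.

\subsection{Notation}
\label{subsec:notation}

We fix $q\geq q_0$ and let $n\to\infty$. Divisors are monic, and $\chi$ is the indicator function of the primes. Put
\[
w:=\lfloor\log_q\log\log n\rfloor,\qquad W:=\prod_{\deg P\leq w}P,\qquad B:=\frac{\varphi(W)}{|W|}\,n,\qquad \pi(f):=B\chi(f).
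\]
Then $\deg W\leq2\log\log n$ and $|W|/\varphi(W)\ll w$. For a class $v$ modulo $W$, let $\E_v$ denote the average over $f\in\MM_n$ with $f\equiv v\pmod W$.

For a real function $\alpha\in C_c^\infty(0,1)$, define
\[
F_\alpha(x):=\int_x^\infty\alpha(y)\,dy,\qquad
\sigma_\alpha(f):=B^{1/2}\sum_{d\mid f}\mu(d)F_\alpha\!\left(\frac{\deg d}{n}\right).
\]
Since $F_\alpha(1)=0$, for $f\in\MM_n$ we have
\begin{equation}
\label{eq:atprime}
\chi(f)\sigma_\alpha(f)\sigma_\beta(f)=\pi(f)\int_0^1\alpha\int_0^1\beta .
\end{equation}
For distinct $h_1,\dots,h_K$, let $\varepsilon=\varepsilon(h_1,\dots,h_K)$ be the sum of $1/|P|$ over the primes $P\nmid W$ that divide some $h_i-h_j$ with $i\neq j$. If the $h_i$ are fixed, then $\varepsilon=0$ for large $n$.

\subsection{Sieve calculations}
\label{subsec:sieve}

Let $\Pi_i$ be the operator on the real space $L^2([0,1]^K)$ that averages over the $i$th variable. The $\Pi_i$ are commuting orthogonal projections. They model the events that the $f+h_i$ are prime, in the following sense.

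\begin{proposition}
\label{prop:sieve}
Let $(h_1,\dots,h_K)$ be admissible, and let $\mathcal Q$ be a real polynomial in $K$ variables of degree at most $2$. Suppose that some $\Phi\in L^2([0,1]^K)$, supported on $x_1+\dots+x_K\leq\theta/4$, satisfies
\[
\langle\mathcal Q(\Pi_1,\dots,\Pi_K)\Phi,\Phi\rangle>0.
\]
Then for every large $n$ there is an $f\in\MM_n$ with $\mathcal Q(\chi(f+h_1),\dots,\chi(f+h_K))>0$.
\end{proposition}

We evaluate the sieve sums by the Fourier method of \cite[Lemma 4.1]{Polymath}. We keep track of the dependence on the shifts, since this is needed for Theorem \ref{thm:asymptotic}.

\begin{lemma}
\label{lem:sieve}
Fix disjoint sets $S,I\subset\{1,\dots,K\}$ with $\#S\leq2$. Fix $\alpha_i,\beta_i\in C_c^\infty(0,1)$ for $i\in I$, and assume that the right endpoints of all their supports have sum at most $\theta/2$. There is a constant $C$ such that
\[
\E_v\prod_{i\in S}\pi(f+h_i)\prod_{i\in I}\sigma_{\alpha_i}(f+h_i)\sigma_{\beta_i}(f+h_i)
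=\prod_{i\in I}\int_0^1\alpha_i\beta_i+O(e^{C\varepsilon}-1)+o(1),
\]
uniformly in distinct $h_1,\dots,h_K$ of degree at most $\theta n$ and in classes $v$ with every $v+h_i$ coprime to $W$.
\end{lemma}

\begin{proof}
Expand the divisor sums. We get $O(q^{\theta n/2})$ terms, indexed by squarefree $d_i,e_i$ coprime to $W$. In each term the congruences on $f$ are either inconsistent or define one class to a modulus $Q$ of degree at most $\theta n$. If this class forces $(f+h_i,Q)\neq1$ for some $i\in S$, the term is zero. Otherwise Theorem \ref{thm:pairs} applies. Its error terms contribute $O(|W|n^Kq^{-3\theta n/2})=o(1)$ in total.

Put $\Lambda_P(u):=(1-1/|P|)^{-1}\one_{P\nmid u}$. In all cases, the main term for the average of $\prod_{i\in S}\pi(f+h_i)\prod_{i\in I}\one_{[d_i,e_i]\mid f+h_i}$ is
\[
\prod_{P\nmid W}\frac1{|P|}\sum_{u\bmod P}\ \prod_{i\in S}\Lambda_P(u+h_i)\prod_{\substack{i\in I\\ P\mid d_ie_i}}\one_{P\mid u+h_i}.
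\]
By Fourier inversion there are rapidly decreasing functions $\widehat F_\alpha$ with
\[
F_\alpha(x)=\int_{\mathbb R}\widehat F_\alpha(\xi)e^{-(1+\mathrm i\xi)x}\,d\xi\qquad(x\geq0).
\]
Write $x_i=e^{-(1+\mathrm i\xi_i)/n}$ and $y_i=e^{-(1+\mathrm i\xi_i')/n}$. The sum of the main terms is then
\begin{equation}
\label{eq:fourier}
B^{\#I}\idotsint\prod_{P\nmid W}E_P\ \prod_{i\in I}\widehat F_{\alpha_i}(\xi_i)\widehat F_{\beta_i}(\xi_i')\,d\xi_i\,d\xi_i',
\end{equation}
where
\[
E_P:=\frac1{|P|}\sum_{u\bmod P}\ \prod_{i\in S}\Lambda_P(u+h_i)\prod_{i\in I}\bigl(1-x_i^{\deg P}\one_{P\mid u+h_i}\bigr)\bigl(1-y_i^{\deg P}\one_{P\mid u+h_i}\bigr).
\]
We always have $E_P=1+O(1/|P|)$. If the $h_i$ are distinct modulo $P$, then
\[
E_P=1-\frac1{|P|}\sum_{i\in I}\bigl(x_i^{\deg P}+y_i^{\deg P}-(x_iy_i)^{\deg P}\bigr)+O(|P|^{-2}).
\]
It follows that
\[
\prod_{P\nmid W}E_P=\bigl(1+O(e^{C\varepsilon}-1)+o(1)\bigr)\prod_{i\in I}\frac{Z(x_i)Z(y_i)}{Z(x_iy_i)},
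\]
where
\[
Z(x):=\prod_{P\nmid W}\left(1-\frac{x^{\deg P}}{|P|}\right)=(1-x)\prod_{P\mid W}\left(1-\frac{x^{\deg P}}{|P|}\right)^{-1}.
\]

For $|x|\leq e^{-1/n}$ we have $|Z(x)|^{\pm1}\ll n$. By rapid decrease, we may therefore restrict \eqref{eq:fourier} to $|\xi_i|,|\xi_i'|\leq\sqrt n$. For $|s|\ll\sqrt n$ we have $Z(e^{-s/n})=(1+o(1))s/B$. Up to the stated errors, \eqref{eq:fourier} is thus the product over $i\in I$ of
\[
\iint\frac{(1+\mathrm i\xi)(1+\mathrm i\xi')}{2+\mathrm i\xi+\mathrm i\xi'}\widehat F_{\alpha_i}(\xi)\widehat F_{\beta_i}(\xi')\,d\xi\,d\xi'
=\int_0^\infty F_{\alpha_i}'F_{\beta_i}'=\int_0^1\alpha_i\beta_i.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sieve}]
The inequality in the hypothesis survives small perturbations in $L^2$. We may therefore assume that $\Phi=\sum_j\prod_i\alpha_{ij}(x_i)$ is a finite sum, where $\alpha_{ij}\in C_c^\infty(0,1)$ and each product is supported on $\sum x_i\leq\theta/4$. By admissibility there is a $v$ with all $v+h_i$ coprime to $W$. Put
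\[
\nu(f):=\Bigl(\sum_j\prod_{i=1}^K\sigma_{\alpha_{ij}}(f+h_i)\Bigr)^2.
\]
By \eqref{eq:atprime} and Lemma \ref{lem:sieve}, whenever $\#S\leq2$ we have
\[
\E_v\,\nu(f)\prod_{i\in S}\chi(f+h_i)=\Bigl\langle\prod_{i\in S}\Pi_i\,\Phi,\Phi\Bigr\rangle+o(1).
\]
Since $\chi^2=\chi$ and $\Pi_i^2=\Pi_i$, the average of $\nu(f)\mathcal Q(\chi(f+h_1),\dots,\chi(f+h_K))$ has a positive limit. The proposition follows because $\nu\geq0$.
\end{proof}

\subsection{A prime in every part}
\label{subsec:bins}

Our weight is a variant of the one in \cite{Maynard}.

\begin{lemma}
\label{lem:weight}
Suppose that $\kappa:=(\log K)^{-1/2}\leq10^{-5}$. There are $M>0$ and a unit vector $\Phi\in L^2([0,1]^K)$, supported on $\sum x_i\leq\kappa$, such that
\[
\Bigl\|\Bigl(1-\frac1M\sum_{i=1}^K\Pi_i\Bigr)\Phi\Bigr\|^2\leq512\kappa.
\]
\end{lemma}

\begin{proof}
Put $a=\kappa/(16K\log K)$ and $b=\kappa/\sqrt K$. Let $g(x)=1/x$ on $[a,b]$, and $g=0$ elsewhere. Then
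\[
L:=\int g=\int xg(x)^2\,dx\in\left[\tfrac12\log K,\log K\right],\qquad
\gamma:=\int g^2\in\left[\frac1{2a},\frac1a\right].
\]
Let $\Phi_0=\gamma^{-K/2}\prod_ig(x_i)$ and $M=KL^2/\gamma$, so that $1\leq1/(64\kappa)\leq M\leq K$. We have $\langle\Pi_i\Phi_0,\Phi_0\rangle=M/K$, and $\langle\Pi_i\Pi_j\Phi_0,\Phi_0\rangle=(M/K)^2$ for $i\neq j$. The operator $\mathcal D=1-M^{-1}\sum\Pi_i$ therefore satisfies $\|\mathcal D\Phi_0\|^2\leq1/M$.

For the probability density $\Phi_0^2$, the $x_i$ are independent, lie in $[0,b]$, and have mean $L/\gamma\leq\kappa/(8K)$. Since $e^{x/b}\leq1+2x/b$ on $[0,b]$, Markov's inequality bounds the probability that $\sum x_i>\kappa$ by
\[
\exp\left(-\frac\kappa b+\frac\kappa{4b}\right)\leq e^{-\sqrt K/2}.
\]
Let $\Phi_1$ be the restriction of $\Phi_0$ to $\sum x_i\leq\kappa$. Then $\|\Phi_1\|^2\geq1/2$. As $\|\mathcal D\|\leq K$, we also have $\|\mathcal D\Phi_1\|\leq M^{-1/2}+Ke^{-\sqrt K/4}\leq2M^{-1/2}$. Hence $\Phi=\Phi_1/\|\Phi_1\|$ satisfies $\|\mathcal D\Phi\|^2\leq8/M\leq512\kappa$.
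\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bins}]
Apply Lemma \ref{lem:weight} to each $\mathcal C_i$ to get $\kappa_i$, $M_i$, and $\Phi_i$. The tensor product $\Phi$ of the $\Phi_i$ is supported where the sum of all the variables is at most $\sum\kappa_i\leq10^{-5}<\theta/4$. Take
\[
\mathcal Q(X):=1-\sum_{i=1}^m\Bigl(1-\frac1{M_i}\sum_{h\in\mathcal C_i}X_h\Bigr)^2.
\]
Then $\langle\mathcal Q(\Pi)\Phi,\Phi\rangle\geq1-512\cdot10^{-5}>0$. For every large $n$, Proposition \ref{prop:sieve} gives an $f\in\MM_n$ such that $\mathcal Q$ is positive at $X_h=\chi(f+h)$. If some $f+\mathcal C_i$ contained no prime, that value would be at most $0$.
\end{proof}

\section{Prime pairs in progressions}
\label{sec:pairs}

For a nonzero polynomial or binary form $F$, let $\delta(F)$ be its degree minus its number of distinct roots. Theorem \ref{thm:pairs} will follow from an estimate for the M\"obius function against the primes.

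\begin{proposition}
\label{prop:mobius}
Let $N\geq100$ and $r=\lfloor N/100\rfloor$. For $i=1,2$, let $a_i,b_i\in\F_q[t]$ be coprime, with $b_i$ monic and
\[
\deg a_i<n_i:=N+\deg b_i\leq n,\qquad\delta(b_i)\leq N/12.
\]
Suppose that $a_1b_2\neq a_2b_1$. Then, for an absolute constant $C_0$ and every $q$,
\[
\Bigl|\sum_{g\in\MM_N}\mu(a_1+b_1g)\vartheta(a_2+b_2g)\Bigr|\leq C_0^{\,n}q^{N-r/2}.
\]
\end{proposition}

\subsection{The geometric setting}

Let $p$ be the characteristic, and let $\Bbbk=\overline{\F}_q$. Cohomology is taken over $\Bbbk$, with coefficients in $\overline{\mathbb Q}_\ell$ for some $\ell\neq p$.

Let $V$ be the space of polynomials of degree at most $N$, viewed as binary forms of degree $N$. Let $\lambda(g)$ be the coefficient of $t^N$, which is the value of the form $g$ at $\infty$. For $g\neq0$,
\[
F_i(g):=\lambda(g)a_i+b_ig
\]
is a nonzero form of degree $n_i$. The set $\MM_N$ consists of the $\F_q$-points of the chart $\A^N=\{\lambda\neq0\}$ of $\PP^N=\PP(V)$.

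Let $U\subset\A^N$ be the affine open set on which $F_1$ and $F_2$ are squarefree, and let $\iota\colon U\to\PP^N$ be the inclusion. Let $\mathcal P_i$ be the lisse sheaf on $U$ given by the permutation representation on the roots of $F_i$. For $0\leq c\leq n_2$, put
\[
\LL_c:=\det\mathcal P_1\otimes{\textstyle\bigwedge^c}\mathcal P_2 .
\]
These sheaves are self-dual and have finite monodromy.

\begin{lemma}
\label{lem:codim}
Put $s=\lfloor N/12\rfloor+6r+2$.
\begin{itemize}
\item[(i)] The locus in $\A^N$ where neither $F_1$ nor $F_2$ is squarefree has codimension at least $2$.
\item[(ii)] The locus in $\PP^N$ where $\delta(F_1)\geq s$ or $\delta(F_2)\geq s$ has codimension greater than $3r$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\A^N$ we take $\lambda=1$. No root of $F_i$ is then a root of $b_i$. So asking $F_i$ to vanish to order $e$ at $y$ is either impossible or prescribes $g$ modulo $(t-y)^e$. Conditions of this kind at distinct points are independent as long as their total order is at most $N$.

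For (i), double roots of $F_1$ and $F_2$ at two different points impose four conditions and depend on two parameters. A common double root imposes two conditions, and it must be one of the finitely many roots of $b_2F_1-b_1F_2=a_1b_2-a_2b_1$.

For (ii), first suppose that $\lambda=1$ and $\delta(F_i)\geq s$. For some $j\leq s$, the polynomial $F_i$ has a divisor of degree $s+j$ with $j$ distinct roots. Since $2s\leq N$, this has codimension at least $s$. Now suppose that $\lambda=0$. Then $F_i=b_ig$, and $\delta(F_i)$ is $\delta(b_i)+\delta(g)$ plus the number of common roots of $b_i$ and $g$. Hence either $\delta(g)\geq3r+1$, or $g$ vanishes at $3r+1$ roots of $b_i$. Each of these has codimension at least $3r+1$ in $\PP^N$.
\end{proof}

\subsection{Vanishing of cohomology}

Fix distinct $y_1,\dots,y_r\in\Bbbk$ that are not roots of $b_1$. A double root of $F_1$ at $y_j$ kills one degree of local cohomology, and we show that these effects add up. The main difficulty is on the hyperplane $\lambda=0$, where $F_1$ and $F_2$ have all the roots of $g$ in common.

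\begin{lemma}
\label{lem:local}
Let $g_0\in V(\Bbbk)$ be nonzero. Suppose that $y_1,\dots,y_r$ are multiple roots of $F_1(g_0)$, and that $\delta(F_i(g_0))<s$ for $i=1,2$. Then the stalk of $R\iota_*\LL_c$ at $[g_0]$ has no cohomology in degrees less than $r$.
\end{lemma}

\begin{proof}
Let $(R,\mathfrak m)$ be the strict henselization of $V$ at $g_0$, and let $U_R\subset\Spec R$ be the preimage of $U$. By smooth base change, the stalk is $R\Gamma(U_R,\LL_c)$.

\emph{Step 1: coordinates adapted to the roots.}
Let $Y\subset\PP^1(\Bbbk)$ consist of $\infty$ and the multiple roots of $F_1(g_0)$ and of $F_2(g_0)$. Split $Y$ into $Y_j=\{y_j\}$ for $1\leq j\leq r$ and the remaining set $Y_0$. Choose a coordinate $z$ on $\PP^1$ whose pole is neither $\infty$ nor a root of $F_1(g_0)F_2(g_0)$. We name points by their $z$-coordinates and write forms as polynomials in $z$. If $y_0$ is the point $t=\infty$, we can normalize so that $\lambda(g)=g(y_0)$.

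Let $g\in R[z]$ be the tautological polynomial. By Hensel's lemma, $F_i(g)$ has a unique monic factor $w_{ij}\in R[z]$ whose reduction modulo $\mathfrak m$ is $\prod_{y\in Y_j}(z-y)^{\ord_yF_i(g_0)}$. Put
\[
m_0=(z-y_0)w_{10}w_{20},\qquad m_j=w_{1j}w_{2j}\quad(1\leq j\leq r).
\]
If $\max(e,e')\geq2$, then $e+e'\leq3\max(e-1,0)+3\max(e'-1,0)$. Therefore
\begin{equation}
\label{eq:room}
\sum_{j=0}^r\deg m_j\leq3+6(s-1)\leq\frac N2+36r+9\leq N+1 .
\end{equation}

Divide with remainder in $R[z]$:
\[
g-g_0=m_ju_j+\rho_j,\qquad\deg\rho_j<\deg m_j .
\]
The coefficients of $u_j$ and $\rho_j$ lie in $\mathfrak m$. So, modulo $\mathfrak m^2$, the polynomial $\rho_j$ is the remainder of $g-g_0$ on division by the reduction $\overline m_j\in\Bbbk[z]$. The $\overline m_j$ are pairwise coprime. By \eqref{eq:room} and the Chinese remainder theorem, the coefficients of $\rho_0,\dots,\rho_r$ are part of a regular system of parameters of $R$. Moreover $\tau:=\lambda(g)-\lambda(g_0)$ equals $\rho_0(y_0)$.

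Write $\Bbbk\{\cdots\}$ for the henselization of a polynomial ring at the origin. With each $\rho_j$ standing for its coefficients, put
\[
T=\Spec\Bbbk\{\tau\},\qquad X_0=\Spec\Bbbk\{\rho_0\},\qquad X_j=\Spec\Bbbk\{\tau,\rho_j\}\quad(1\leq j\leq r).
\]
Each $X_j$ is essentially smooth over $T$, and $\Spec R\to X_0\times_T\dots\times_TX_r$ is essentially smooth. The polynomial
\begin{equation}
\label{eq:model}
(\lambda(g_0)+\tau)a_i+b_i(g_0+\rho_j)
\end{equation}
is defined over $X_j$. It reduces to $F_i(g_0)$, and it is congruent to $F_i(g)$ modulo $m_j$, so it is divisible by $w_{ij}$. By the uniqueness in Hensel's lemma, $w_{ij}$ is defined over $X_j$.

Let $U_j\subset X_j$ be the open set where $\lambda\neq0$ and $w_{1j},w_{2j}$ are separable. Let $\mathcal P_{ij}$ be the permutation sheaf of $w_{ij}$ on $U_j$. The roots of $F_i(g_0)$ outside $Y$ are simple, so they lift to $R$. Hence $U_R$ is the preimage of $U_0\times_T\dots\times_TU_r$, and on it $\mathcal P_i$ is the direct sum of the $\mathcal P_{ij}$ and a constant sheaf. Thus $\LL_c$ is a direct sum of external products
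\begin{equation}
\label{eq:product}
\mathcal G_0\boxtimes\dots\boxtimes\mathcal G_r,\qquad
\mathcal G_j=\det\mathcal P_{1j}\otimes{\textstyle\bigwedge^{c_j}}\mathcal P_{2j}.
\end{equation}

\emph{Step 2: one factor.}
Let $\bar\eta$ be a geometric generic point of $T$. We claim that
\begin{equation}
\label{eq:H0}
H^0(U_{j,\bar\eta},\mathcal G_j)=0\qquad(1\leq j\leq r).
\end{equation}
Let $e=\deg w_{1j}\geq2$. For $i=1$, write \eqref{eq:model} as $w_{1j}w'$. Differentiating at the closed point with $\tau$ fixed gives
\[
b_1\,d\rho_j\equiv\overline{w'}\,dw_{1j}\pmod{(z-y_j)^e}.
\]
Neither $b_1$ nor $\overline{w'}$ vanishes at $y_j$, and $\deg m_j\geq e$. So the map $(\tau,w_{1j})\colon X_j\to T\times\A^e$ is essentially smooth.

Let $\widetilde X\to X_j$ be the finite flat cover that orders the roots $x_1,\dots,x_e$ of $w_{1j}$. It has a single closed point, so it is strictly local. By base change, $(\tau,x_1,\dots,x_e)$ defines an essentially smooth map $\widetilde X\to T\times\A^e$. By local acyclicity of smooth morphisms, $\widetilde X_{\bar\eta}$ is connected. It is also normal, and hence irreducible.

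The divisor $x_1=x_2$ of $\widetilde X$ is essentially smooth over $T$, so it dominates $T$. The polynomial $w_{2j}$ is separable at its generic point. Otherwise, on taking its image in $X_j$ and pulling back to $\Spec R$, we would find a divisor in $\{\lambda\neq0\}$ along which neither $F_1$ nor $F_2$ is squarefree. This would contradict Lemma \ref{lem:codim}(i).

Let $\Omega\subset\widetilde X_{\bar\eta}$ be the open set where $w_{2j}$ is separable. It is normal and connected, and it contains a geometric point fixed by the transposition $(1\,2)$. A section of $\mathcal G_j$ pulls back to a section of the lisse sheaf $\bigwedge^{c_j}\mathcal P_{2j}$ over a dense open subset of $\Omega$, and $(1\,2)$ changes its sign. By normality this section extends to $\Omega$. The sheaf comes from $X_j$, so $(1\,2)$ acts trivially on its stalk at a fixed point. The section therefore vanishes at that point, and hence everywhere. This proves \eqref{eq:H0}.

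\emph{Step 3: the product.}
We use two K\"unneth formulas. Derived direct images commute with external products over a field \cite[Th.~finitude]{SGA}. Nearby cycles commute with external products over a henselian trait, by a theorem of Gabber \cite[Th\'eor\`eme 4.7]{Illusie}. Neither statement assumes tameness. They apply here because all our data descend to \'etale neighborhoods of finite type over $T$.

Together with smooth base change and \eqref{eq:product}, they express $R\Gamma(U_{R,\bar\eta},\LL_c)$ as a direct sum of complexes
\[
\bigotimes_{j=0}^rR\Gamma(U_{j,\bar\eta},\mathcal G_j).
\]
By \eqref{eq:H0}, these are concentrated in degrees at least $r$.

If $\lambda(g_0)=0$, then $U_R$ lies over the generic point of $T$. The Hochschild--Serre spectral sequence then gives the same vanishing for $R\Gamma(U_R,\LL_c)$. If $\lambda(g_0)\neq0$, then near $g_0$ the space $V$ is the product of $\A^N$ and the $\lambda$-line, and $R\iota_*\LL_c$ is pulled back from the first factor. It is therefore locally acyclic over the $\lambda$-line, and $R\Gamma(U_R,\LL_c)=R\Gamma(U_{R,\bar\eta},\LL_c)$.
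\end{proof}

\begin{lemma}
\label{lem:vanishing}
We have $H^i_c(U,\LL_c)=0$ for $i>2N-r$.
\end{lemma}

\begin{proof}
The condition that $F_1(g)$ vanish doubly at $y_1,\dots,y_r$ defines a linear subspace of $\PP^N$ of dimension at least $N-2r$. The locus in Lemma \ref{lem:codim}(ii) has dimension less than $N-3r$, so a general $r$-plane $\Sigma$ in this subspace avoids it. Put $\mathcal K=R\iota_*\LL_c$. Lemma \ref{lem:local} applies at every closed point of $\Sigma$, and hence $H^i(\Sigma,\mathcal K)=0$ for $i<r$.

Since $\iota$ is an affine open immersion, $\mathcal K[N]$ is perverse, and so is its Verdier dual. By Artin's theorem, a perverse sheaf on an affine variety has no cohomology in positive degrees \cite[\S4.1]{BBD}. The complement of $\Sigma$ is covered by $N-r$ affine open sets, so on it the dual has no cohomology in degrees above $N-r-1$. By duality, $H_c^i(\PP^N\setminus\Sigma,\mathcal K)=0$ for $i\leq r$. The exact sequence
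\[
H_c^i(\PP^N\setminus\Sigma,\mathcal K)\longrightarrow H^i(U,\LL_c)\longrightarrow H^i(\Sigma,\mathcal K)
\]
now shows that $H^i(U,\LL_c)=0$ for $i<r$. Poincar\'e duality finishes the proof.
\end{proof}

\subsection{Betti numbers}

\begin{lemma}
\label{lem:betti}
We have $\sum_i\dim H^i_c(U,\LL_c)\leq e^{O(n)}$, with an absolute implied constant.
\end{lemma}

\begin{proof}
As in Katz \cite{KatzBetti}, we first reduce to Euler characteristics, which we denote by $\mathrm{Eu}$. By Poincar\'e duality it does not matter whether we use compact supports.

Take a general flag of affine subspaces $Z_0\subset\dots\subset Z_N=\A^N$, and let $\beta_j$ be the total Betti number of $\LL_c$ on $U\cap Z_j$. By Deligne's weak Lefschetz theorem \cite[Corollary 3.4.1]{KatzACT}, restriction from $U\cap Z_j$ to $U\cap Z_{j-1}$ is injective on $H^i$ for $i<j$. As $U\cap Z_j$ is affine, it has no cohomology above degree $j$. Hence
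\[
\beta_j\leq2\beta_{j-1}+|\mathrm{Eu}(U\cap Z_j,\LL_c)|,\qquad\beta_0\leq2^n.
\]
It suffices to show that $|\mathrm{Eu}(U\cap Z,\LL_c)|\leq e^{O(n)}$ for every affine subspace $Z$. From now on we use compact supports.

If a finite group $\Gamma$ acts freely on a quasi-projective variety $X$, and $\rho$ is a representation of $\Gamma$, then
\[
\mathrm{Eu}(X/\Gamma,\rho)=\frac1{\#\Gamma}\sum_{\gamma\in\Gamma}\tr\rho(\gamma)\sum_i(-1)^i\tr(\gamma\mid H^i_c(X)).
\]
The inner sum vanishes unless $\gamma$ has $p$-power order \cite[Theorem 3.2]{DL}. Now consider a linear combination of constructible sheaves with finite monodromy on each stratum of some stratification. Applying the formula on each stratum, we see that its Euler characteristic depends only on the traces of monodromy elements of $p$-power order. We will match these traces for $\LL_c$ using varieties defined by equations of low degree.

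Choose $l\in\{2,3\}$ different from $p$, and a primitive $l$th root of unity $\zeta$. A \emph{tower} on a monic polynomial $E$ is a factorization into monic polynomials
\[
E=\prod_{i\geq0}\prod_{j=1}^{l-1}E_{ij}^{\,l^i}.
\]
We give it the weight $\zeta^{\sum_{i,j}j\deg E_{ij}}$. Let $\gamma$ be a permutation of the distinct roots of $E$ that preserves multiplicities and has $p$-power order. Put $\mu_\gamma(E)=(-1)^{\#\text{orbits}}$ if $E$ is squarefree, and $\mu_\gamma(E)=0$ otherwise. Then the $\gamma$-invariant towers have total weight $\mu_\gamma(E)$. Indeed, the total is a product over the orbits. An orbit of size $o$ and multiplicity $m$ contributes the coefficient of $u^m$ in
\[
\prod_{i\geq0}\prod_{j=1}^{l-1}\bigl(1-\zeta^{jo}u^{l^i}\bigr)^{-1}=\prod_{i\geq0}\frac{1-u^{l^i}}{1-u^{l^{i+1}}}=1-u,
\]
where we used that $l\nmid o$.

Extend $\LL_c$ by zero to $Z$. The trace of a monodromy element $\gamma$ of $p$-power order is
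\[
(-1)^{n_1+c}\,\mu_\gamma(F_1)\Bigl(\sum_{\substack{F_2=EE'\\ \deg E=c}}\mu_\gamma(E)\Bigr)\Bigl(\sum_{F_2=G^2G'}\mu_\gamma(G)\Bigr),
\]
with both sums over $\gamma$-invariant monic factorizations. The last sum is the indicator that $F_2$ is squarefree.

Consider the data of a point $g\in Z$, factorizations $F_2(g)=EE'=G^2G'$ with $\deg E=c$, and towers on $F_1(g)$, $E$, and $G$. Once all the degrees are specified, these data form a variety $X$ that is finite over $Z$. The trace of $\gamma$ on the direct image of the constant sheaf on $X$ counts the invariant data. So $\mathrm{Eu}(U\cap Z,\LL_c)$ is a sum of the numbers $\mathrm{Eu}(X)$, with roots of unity as coefficients.

There are $(n+1)^{O(\log n)}$ choices of degrees. A tower can be written as $E_0=E$ and $E_i=E_{i+1}^l\prod_jE_{ij}$, with $\deg E_i\leq n/2^i$. Each $X$ is therefore cut out by equations of degree at most $5$ in $O(n)$ variables. By a theorem of Wan and Zhang \cite[\S1.1]{WZ}, a subvariety of $\A^M$ cut out by equations of degree at most $d$ has total compactly supported Betti number at most $3(24d+12)^M$. This gives $|\mathrm{Eu}(X)|\leq e^{O(n)}$, as required.
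\end{proof}

\subsection{Assembling the estimates}

\begin{proof}[Proof of Proposition \ref{prop:mobius}]
The summand vanishes unless $g\in U(\F_q)$. At such a point Frobenius acts on $\det\mathcal P_1$ by $(-1)^{n_1}\mu(F_1)$, and
\[
\sum_c(-u)^c\tr\bigl(\mathrm{Frob}_g\mid{\textstyle\bigwedge^c}\mathcal P_2\bigr)=\prod_{P\mid F_2}(1-u^{\deg P}).
\]
The derivative of the right side at $u=1$ is $-\vartheta(F_2)$. Thus
\[
\mu(F_1)\vartheta(F_2)=\sum_{c=0}^{n_2}(-1)^{n_1+c+1}c\,\tr(\mathrm{Frob}_g\mid\LL_c).
\]
Sum over $g$ by the Grothendieck--Lefschetz trace formula. By Deligne's theorem \cite{Deligne}, the eigenvalues of Frobenius on $H^i_c(U,\LL_c)$ have absolute value at most $q^{i/2}$. Lemmas \ref{lem:vanishing} and \ref{lem:betti} give the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
We take $q_0=\max(4,C_0^{2000})$. The case $S=\emptyset$ is trivial. The case $\#S=1$ follows from Weil's estimate \cite[Chapter 4]{Rosen}
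\begin{equation}
\label{eq:weil}
\sum_{\substack{f\in\MM_n\\ f\equiv b\ (\mathrm{mod}\ Q)}}\vartheta(f)=\frac{q^n}{\varphi(Q)}+O\bigl((1+\deg Q)q^{n/2}\bigr)\qquad\text{for }(b,Q)=1 .
\end{equation}

If $\#S=2$, we may translate so that $S=\{0,h\}$. Split the class $a$ into $|h|\leq q^{\theta n}$ classes modulo $Qh$. The classes violating the coprimality condition contribute nothing. By the Chinese remainder theorem, the main terms of the others add up to the main term for $Q$. So we may assume that $h\mid Q$ and $\deg Q\leq2\theta n$, provided that we obtain an error of $O_q(q^{n-3\theta n})$ in the unnormalized sum.

At a cost of $O(n^2q^{n/2})$, replace $\vartheta(f)$ by the von Mangoldt function $-\sum_{d\mid f}\mu(d)\deg d$. Only $d$ coprime to $Q$ occur, and these are coprime to $h$.

By \eqref{eq:weil} to the modulus $dQ$, the terms with $\deg d\leq n/4$ contribute
\begin{equation}
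\label{eq:small}
-\frac{q^n}{\varphi(Q)}\sum_{\substack{\deg d\leq n/4\\ (d,Q)=1}}\frac{\mu(d)\deg d}{\varphi(d)}+O(n^2q^{3n/4}).
\end{equation}
We have $\sum_{(d,Q)=1}\mu(d)u^{\deg d}/\varphi(d)=(1-u)G(u)$, where
\[
G(u)=\prod_{P\mid Q}\left(1-\frac{u^{\deg P}}{|P|}\right)^{-1}\prod_{P\nmid Q}\frac{1-u^{\deg P}/(|P|-1)}{1-u^{\deg P}/|P|}.
\]
The function $G$ is holomorphic for $|u|<q$, and it is $O(|Q|)$ on $|u|=\sqrt q$. By Cauchy's estimate, the sum in \eqref{eq:small} is $-G(1)+O_q(n|Q|q^{-n/8})$. Since $G(1)=\Sing_Q(S)|Q|/\varphi(Q)$, we obtain the desired main term.

The remaining terms are at most
\[
n\sum_{n/4<j\leq n}\ \sum_{\substack{m\in\MM_{n-j}\\ (m,Q)=1}}\Bigl|\sum_{\substack{d\in\MM_j\\ dm\equiv a\ (\mathrm{mod}\ Q)}}\mu(d)\vartheta(dm+h)\Bigr|.
\]
If $\delta(m)>n/120$, then $m$ is divisible by the square of a polynomial of degree at least $n/240$. There are $O(q^{n-j-n/240})$ such $m$ in $\MM_{n-j}$, so they contribute $O(n^3q^{n-n/240})$.

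For the other $m$, write $d=a_1+Qg$, where $a_1$ is the remainder of $a/m$ modulo $Q$. Here $g$ runs over $\MM_N$ with $N=j-\deg Q\geq n/5$. We apply Proposition \ref{prop:mobius} with
\[
b_1=Q,\qquad a_2=ma_1+h,\qquad b_2=mQ .
\]
Its hypotheses hold for large $n$. The polynomial $a_2$ is congruent to $a+h$ modulo $Q$ and to $h$ modulo $m$, so $(a_2,b_2)=1$. We have $a_1b_2-a_2b_1=-hQ\neq0$. Finally, $\delta(b_i)\leq\delta(m)+\deg Q\leq n/60\leq N/12$. These $m$ therefore contribute
\[
\ll_q n^2C_0^{\,n}q^{n-n/1000}\leq n^2q^{n-5\theta n},
\]
which completes the proof.
\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{Almost all tuples are prime-producing}
\label{subsec:tree}

The idea is to arrange exceptional tuples along the branches of a tree, and to apply Theorem \ref{thm:bins} with one part for each set of siblings.

\begin{proof}[Proof of Theorem \ref{thm:main}]
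Choose integers $K_1,\dots,K_k$ in turn so that
\[
K_1\cdots K_{j-1}(\log K_j)^{-1/2}\leq10^{-5}2^{-j}.
\]
Put $T=\sum_{j=1}^kK_1\cdots K_j$ and $W_0=\prod_{|P|\leq T}P$. If $q>T$ then $W_0=1$, so $|W_0|$ is bounded in terms of $k$ alone. For a class $v$ modulo $W_0$, let
\[
\mathcal A_v:=\{h\in\F_q[t]:(v+h,W_0)=1\}.
\]
Every admissible tuple has its entries in some $\mathcal A_v$. Conversely, every subset of $\mathcal A_v$ with at most $T$ elements is admissible.

Fix $v$, and consider tuples of distinct elements of $\mathcal A_v$. Call a $k$-tuple \emph{bad} if it is not prime-producing. For $j=k-1,\dots,0$ in turn, call $(h_1,\dots,h_j)$ bad if $(h_1,\dots,h_j,h)$ is bad for at least $T$ values of $h$. We claim that the empty tuple is not bad.

Suppose that it is. Take a rooted tree of depth $k$ in which each vertex of depth $j-1$ has $K_j$ children. It has $T$ vertices other than the root. We label these from the top down with distinct elements of $\mathcal A_v$, so that the labels along each path from the root form a bad tuple. This is possible because at each step there are at least $T$ candidates, and fewer than $T$ labels have been used.

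For each vertex $u$ that is not a leaf, let $\mathcal C_u$ be the set of labels of its children. These sets are disjoint, their union is admissible, and
\[
\sum_u(\log\#\mathcal C_u)^{-1/2}=\sum_{j=1}^kK_1\cdots K_{j-1}(\log K_j)^{-1/2}\leq10^{-5}.
\]
By Theorem \ref{thm:bins}, there are infinitely many $f$ such that every $f+\mathcal C_u$ contains a prime. For such an $f$ we can walk from the root to a leaf, always moving to a child whose label $h$ makes $f+h$ prime. Some leaf is reached for infinitely many $f$. Its $k$-tuple is prime-producing, which contradicts the construction. This proves the claim.

It follows that every bad $k$-tuple has an index $j$ such that $(h_1,\dots,h_j)$ is bad while $(h_1,\dots,h_{j-1})$ is not. Given $j$ and the other entries, there are fewer than $T$ choices for $h_j$. So at most $kTH^{k-1}$ bad $k$-tuples have their entries in $\HH$. Summing over $v$ gives the theorem with $C_k=kT\max_q|W_0|$.
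\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lacunary}]
For each $D$ and each $v$, there are finitely many tuples of length less than $k$ whose entries have degree at most $D$. Each of them that is not bad has finitely many bad extensions by one entry. Let $\psi(D)$ exceed $D$ and the degrees of all these new entries, for all $v$. By induction on $j$, no initial segment of a tuple as in the corollary is bad.
\end{proof}

\subsection{The asymptotic formula}
\label{subsec:asymptotic}

Here we add one prime at a time. We majorize the primes already present by sieve weights, so that Cauchy--Schwarz again leaves only two primes to be counted.

\begin{proof}[Proof of Theorem \ref{thm:asymptotic}]
We use the notation of \S\ref{subsec:notation}. For a class $v$ modulo $W$, let $\HH_v$ be the set of $h$ with $\deg h<D$ and $(v+h,W)=1$. For large $n$ we have $D\geq\deg W$, so $\HH_v$ has $H':=H\varphi(W)/|W|$ elements. Note that
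\[
B/H'=n/H=o(1).
\]
Averages over tuples below are taken over distinct elements of $\HH_v$, and all estimates are uniform in $v$.

We first show that $\varepsilon$ is negligible on average. For distinct random $h,h'\in\HH_v$, the probability that $d\mid h-h'$ is $O(H/(H'|d|))=O(w/|d|)$. For fixed $C$, the average of $\prod_{P\mid h-h',\,P\nmid W}(1+C/|P|)$ is therefore $1+O(wq^{-w})$. By H\"older's inequality, for tuples of any fixed length and any fixed $C$,
\begin{equation}
\label{eq:epsilon}
\text{the average of }e^{C\varepsilon}\text{ is }1+o(1).
\end{equation}

Put $J_v(h_1,\dots,h_j):=\E_v\prod_{i\leq j}\pi(f+h_i)$. Sorting $f$ by its class modulo $W$ gives
\[
\frac1{q^n}\sum_{f\in\MM_n}\prod_{i=1}^k\vartheta(f+h_i)-\Sing(\mathbf h)
=\frac1{|W|}\left(\frac H{H'}\right)^k\sum_{v:\ \mathbf h\in\HH_v^k}\bigl(J_v(\mathbf h)-\Sing_W(\mathbf h)\bigr).
\]
Moreover $\Sing_W(\mathbf h)=1+O(e^{C\varepsilon}-1)+o(1)$. By \eqref{eq:epsilon}, it suffices to show that $|J_v(\mathbf h)-1|$ has average $o(1)$. Since $J_v=1$ on the empty tuple, this will follow once we show, for each $j<k$, that
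\begin{equation}
\label{eq:increment}
|J_v(h_1,\dots,h_j,h)-J_v(h_1,\dots,h_j)|
\end{equation}
has average $o(1)$.

Fix $\alpha\in C_c^\infty(0,\theta/(4k))$ with integral $1$, and put
\[
\nu(f):=\prod_{i\leq j}\sigma_\alpha(f+h_i)^2,\qquad G_h(f):=\pi(f+h)-1 .
\]
By \eqref{eq:atprime}, we have $\prod_{i\leq j}\pi(f+h_i)\leq\nu(f)$. Let $h$ and $h'$ range over $\HH_v\setminus\{h_1,\dots,h_j\}$. For suitable signs $s_h$, the sum of \eqref{eq:increment} over $h$ is at most
\begin{equation}
\label{eq:cs}
\E_v\,\nu\Bigl|\sum_hs_hG_h\Bigr|\leq(\E_v\nu)^{1/2}\Bigl(\sum_{h,h'}|\E_v\,\nu G_hG_{h'}|\Bigr)^{1/2}.
\end{equation}

Lemma \ref{lem:sieve} gives $\E_v\nu\ll e^{C\varepsilon}$. If $h\neq h'$, the four terms of $\nu G_hG_{h'}$ all have the main term $(\int\alpha^2)^j$ in that lemma. These main terms cancel, so
\[
\E_v\,\nu G_hG_{h'}=O(e^{C\varepsilon}-1)+o(1).
\]
On the diagonal we use $G_h^2\leq B\pi(f+h)+1$, which gives $\E_v\,\nu G_h^2\ll Be^{C\varepsilon}$.

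Divide \eqref{eq:cs} by $H'$ and average over $h_1,\dots,h_j$. By Cauchy--Schwarz and \eqref{eq:epsilon}, the average of \eqref{eq:increment} is
\[
\ll\bigl(B/H'+o(1)\bigr)^{1/2}=o(1).\qedhere
\]
\end{proof}

\end{document}
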